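\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{RHP}[theorem]{RHP}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cT}{\mathcal T}\newcommand{\cH}{\mathcal H}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\hcap}{hcap}\DeclareMathOperator{\dist}{dist}

\title{Rayleigh statistics and Painlev\'e--III universality for rogue waves in soliton gases of the Focusing Nonlinear Schr\"odinger Equation}
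\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the probability and the shape of large waves in stationary soliton gases of the focusing nonlinear Schr\"odinger equation, defined as limits of finite-gap solutions with uniformly random phases. If the spectral support has half-plane capacity $h$, the amplitude exceeds $A$ with probability $\exp(-(1+o(1))A^2/2h)$, whatever the density of the gas. Conditioned on this event, the rescaled field converges to the \textit{Painlev\'e--III} rogue wave of infinite order. For soliton condensates attached to the real axis, the amplitude is exactly \textit{Rayleigh} distributed. The same conclusions hold for the long-time statistics of a plane wave perturbed by small Gaussian noise on a large circle. This proves the Rayleigh law for modulational instability found numerically by Agafontsev and Zakharov. The main tool is an exact formula for the amplitude distribution of any finite-gap solution in terms of Bergman kernels.
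\end{abstract}

\section{Introduction}

Rogue waves are rare, short-lived events in which a wave field rises far above its usual level. A theory of them should say how often they occur and what they look like. Both in deep water and in optical fibers, the standard setting for these questions is the focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
i\psi_t+\tfrac12\psi_{xx}+|\psi|^2\psi=0 .
\end{equation}

The traditional model of the shape is the Peregrine breather. Bilman, Ling and Miller \cite{BLM} showed that its higher-order analogues converge, after rescaling, to a solution $\Psi_{III}$ governed by the Painlev\'e--III hierarchy, the \textit{rogue wave of infinite order}. Gkogkou, Mazzuca and McLaughlin \cite{GMM} obtained $\Psi_{III}$ from $N$-soliton solutions with random eigenvalues, and a Painlev\'e--V profile when the eigenvalues spread over a distance of order $N$. Their norming constants are tuned to give the largest possible peak. This leaves open whether a field with random phases selects such a profile, and with what probability.

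On the statistical side, the basic example is a plane wave with small noise. Agafontsev and Zakharov \cite{AZ} found numerically that it evolves into a strongly nonlinear stationary state in which, surprisingly, $\PP(|\psi|>A)=e^{-A^2}$; see \cite{Kraych} for experiments. Gelash et al.\ \cite{Gelash} reproduced this state numerically with a dense soliton gas, which is a \textit{soliton condensate} in the spectral theory of El and Tovbis \cite{ET}. That theory yields the mean intensity and the kurtosis \cite{BT,Congy,TW}. Recently, Congy and El \cite{CE} proposed distributions for other gases, taking the numerical Rayleigh law as an input, and Agafontsev \cite{Ag} compared the rogue waves of the stationary state with several exact solutions. The large deviation approach to rogue waves goes back to \cite{DGV}, and it is rigorous in weakly nonlinear regimes \cite{GGKS}. For the defocusing equation, a formula for the intensity distribution was derived from the Bose gas in \cite{DV}. We know of no earlier proof of the Rayleigh law, of a sharp tail, or of a limit shape in a focusing soliton gas.

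Our starting point is the Lax pair of \eqref{NLS},
\begin{equation}\label{Lax}
\Phi_x=\begin{pmatrix}-iz&\psi\\-\bar\psi&iz\end{pmatrix}\Phi,\qquad
\Phi_t=\begin{pmatrix}-iz^2+\frac i2|\psi|^2&z\psi+\frac i2\psi_x\\-z\bar\psi+\frac i2\bar\psi_x&iz^2-\frac i2|\psi|^2\end{pmatrix}\Phi .
\end{equation}
Separation of variables turns certain averages over a finite-gap torus into determinants of periods. This idea is classical \cite{FFM,NS}. The new observation is that, for Legendre polynomials of a suitable squared eigenfunction, the determinant is a product of Bergman kernels. It therefore has a variational description, which survives the limit of infinite genus and gives the distribution of the amplitude. The shape then follows from a rigidity argument: a very large wave is nearly critical for every flow of the NLS hierarchy, and $\Psi_{III}$ is the only admissible critical point.

Section \ref{sec:res} states the results, and Section \ref{sec:exact} proves the exact formula. Sections \ref{sec:prob}, \ref{sec:shape} and \ref{sec:MI} treat the probability, the shape and the noisy plane wave. Two technical lemmas are proved in the Appendices.

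\section{Statement of the results}\label{sec:res}

Let $\HH$ be the upper half-plane. On $\C^3$, with basis $e_1,e_2,e_3$, we write $a\cdot b$ for the bilinear product, $|a|$ for the Hermitian norm, and $a\cdot\sigma=\sum a^j\sigma_j$ with the Pauli matrices $\sigma_j$. A smooth $\psi$ determines a unique formal series $S(z)=e_3+\sum_{j\ge1}S_jz^{-j}$ such that
\begin{equation}\label{Sx}
S\cdot S=1,\qquad \partial_xS=2(ze_3+S_1)\times S,\qquad S_1=-(\Im\psi,\Re\psi,0).
\end{equation}
The $S_j\in\R^3$ are differential polynomials in $\psi,\bar\psi$. The NLS hierarchy consists of the commuting flows
\begin{equation}\label{flows}
\partial_kS=2(z^kS)_+\times S=-2(z^kS)_-\times S,\qquad k\ge0,
\end{equation}
where $(\cdot)_+$ is the polynomial part and $(\cdot)_-$ the rest. The flow $\partial_0$ rotates the phase of $\psi$, while $\partial_1=\partial_x$ and $\partial_2=\partial_t$.

\begin{definition}[Random finite-gap solution]
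Let $\Lambda=\{\lambda_1,\dots,\lambda_N\}\subset\HH$ consist of distinct points. Put $R(z)=\prod(z-\lambda_j)(z-\bar\lambda_j)$, $y=\sqrt R$, and
\[
\cT_\Lambda=\{L\in\R^3[z]:\ L=z^Ne_3+O(z^{N-1}),\ L\cdot L=R\},\qquad S=L/y .
\]
This is an $N$-torus on which the flows \eqref{flows} act transitively by translations \cite{BBEIM,Previato}. We denote by $\psi_\Lambda$ the solution of \eqref{NLS} with $L$ at $(x,t)=(0,0)$ drawn from Haar measure. Equivalently, all its phases are independent and uniform.
\end{definition}

Unless indicated otherwise, $\psi$ and $S$ are evaluated at $(x,t)=(0,0)$ in probabilistic statements. A two-valued function $u$ on $\HH\setminus\Lambda$ is \textit{twisted} if $uy$ is single-valued. For $z\in\HH\setminus\Lambda$ and $k\ge1$, let
\begin{equation}\label{beta}
\zeta(w)=\frac{w-z}{w-\bar z},\qquad m_k=\frac k\pi|\zeta|^{2k-2}|\zeta'|^2,\qquad
\beta_k^\Lambda(z)=\sup_u\frac{|u(z)|^2}{\int_\HH|u|^2m_k\,dA},
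\end{equation}
where $u$ ranges over twisted holomorphic functions and $dA$ is area. Note that $m_k$ is a probability density. Let $P_n$ be the Legendre polynomials and $I_0$ the modified Bessel function.

\begin{theorem}\label{thm:exact}
For every $\Lambda$, $z\in\HH\setminus\Lambda$, $n\ge1$ and $s>0$,
\begin{equation}\label{exact}
\E\,P_n(|S(z)|^2)=\prod_{k=1}^n\beta^\Lambda_k(z),\qquad
\E\,I_0(s|\psi_\Lambda|)=\lim_{n\to\infty}\prod_{k=1}^n\beta_k^\Lambda\Big(\frac{2in}s\Big).
\end{equation}
\end{theorem}
By phase invariance, $\E I_0(s|\psi_\Lambda|)=\E e^{s\Re\psi_\Lambda}$. So \eqref{exact} determines the law of $\psi_\Lambda(0,0)$.

We now let the genus grow. Let $K\subset\overline\HH$ be compact, and suppose that $K\cup\R$ has finitely many components, none of them a point. Let $\Omega$ be the unbounded component of $\HH\setminus K$, and $\omega_\Omega(z,\cdot)$ its harmonic measure. The \textit{half-plane capacity} of $K$ is
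\[
h=\hcap K=\lim_{\eta\to\infty}\eta\int\Im a\;\omega_\Omega(i\eta,da).
\]
If $\Omega$ is simply connected, it has a conformal map onto $\HH$ of the form $z+h/z+O(z^{-2})$. For instance, $\hcap[0,ib]=b^2/2$.

\begin{definition}\label{def:conf}
A sequence of finite sets $\Lambda_N\subset\HH$ is \textit{confined to} $K$ if
\begin{enumerate}
\item[(i)] on each domain $\Omega'\Subset\Omega$, the corresponding $y$ has a single-valued zero-free branch for large $N$;
\item[(ii)] $\sup_N\E|\partial_x^m\psi_{\Lambda_N}|^p<\infty$ for all $m$ and $p$.
\end{enumerate}
\end{definition}
We show in Section \ref{sec:prob} that (ii) is automatic if the $\Lambda_N$ lie in a fixed bounded set.

The next two assumptions share the following data. The set $K$ is a finite union of compact smooth arcs and closures of bounded Lipschitz domains. The corresponding open arcs and open domains are disjoint and lie in $\HH$. They carry a probability measure $\rho$, with continuous positive density with respect to length or area. Finally, $z_1,\dots,z_N\in\HH$ are uniformly bounded points, depending on $N$, such that for some $C,\alpha>0$
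\begin{equation}\label{points}
\frac1N\sum_j\delta_{z_j}\to\rho\ \text{ weakly},\qquad \#\{j:|z_j-a|<r\}\le1+CNr^\alpha\quad(a\in\C,\ r>0).
\end{equation}

\begin{assumption}[Soliton gas]\label{as:gas}
We have $\Lambda_N=\{z_j\pm d_j\}_{j=1}^N\subset\HH$, where $\max_j\dist(z_j,K)\to0$ and $e^{-\tau N}\le|d_j|\le N^{-1-1/\alpha}$ for a fixed $\tau>0$.
\end{assumption}

\begin{assumption}[Soliton condensate]\label{as:cond}
The domain $\Omega$ is simply connected. The sets $\Lambda_N$ are confined to $K$ and contain $z_1,\dots,z_N$, and $\min_j\dist(z_j,\R\cup\Lambda_N\setminus\{z_j\})\ge e^{-o(N)}$.
\end{assumption}

These correspond to the exponential and sub-exponential band scalings of \cite{ET}. In both cases the laws of $\psi_{\Lambda_N}$ are tight on $C^\infty(\R^2)$. We call any limit point a \textit{soliton gas}, respectively a \textit{soliton condensate}, on $K$. It is a stationary random solution of \eqref{NLS}.

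\begin{theorem}[Rayleigh law]\label{thm:ray}
For every soliton condensate on $K$, the value $\psi(x,t)$ is a complex Gaussian variable, and
\[\PP(|\psi(x,t)|>A)=e^{-A^2/2h}\qquad\text{for all }A\ge0.\]
\end{theorem}

\begin{theorem}[Probability of a rogue wave]\label{thm:tail}
For every soliton gas on $K$,
\begin{equation}\label{tail}
\lim_{A\to\infty}A^{-2}\log\PP(|\psi(x,t)|>A)=-\frac1{2h}.
\end{equation}
\end{theorem}

\begin{theorem}[Shape of a rogue wave]\label{thm:shape}
Let $\psi$ be a soliton gas or a soliton condensate, and put $a=|\psi(0,0)|$. Conditioned on $a>A$, as $A\to\infty$,
\begin{equation}\label{rescaled}
\frac4{\psi(0,0)}\,\psi\Big(\frac{4X}a,\frac{16T}{a^2}\Big)\longrightarrow\Psi_{III}(X,T)
\end{equation}
in probability in $C^\infty(\R^2)$. Here $\Psi_{III}$ is the rogue wave of infinite order with $\Psi_{III}(0,0)=4$, defined by RHP \ref{rhp}.
\end{theorem}

\begin{remark}
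The exponent in \eqref{tail} depends neither on $\rho$ nor on the band widths, and the shape does not even depend on $K$. Very large waves are not Peregrine breathers: at the peak, $\psi_{xx}/(|\psi|^2\psi)$ equals $-4/3$ for $\Psi_{III}$ and $-32/27$ for the Peregrine breather.
\end{remark}

The last result makes no assumption on phases or spectra. Fix a continuous, rapidly decreasing function $\mathsf a:\R\to(0,\infty)$ and independent standard complex Gaussians $g_n$. Let $\psi^\ell$ solve \eqref{NLS} with the $\ell$-periodic datum
\begin{equation}\label{noise}
\psi^\ell(x,0)=1+\phi(x),\qquad \phi(x)=\varepsilon_\ell\sum_{n\in\Z}\mathsf a\Big(\frac{2\pi n}\ell\Big)g_ne^{2\pi inx/\ell}.
\end{equation}

\begin{theorem}[Modulational instability]\label{thm:MI}
There is an absolute constant $p_0$ such that the following holds if $0<\varepsilon_\ell\le\ell^{-p_0}$ and $\log(1/\varepsilon_\ell)=o(\ell)$.
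\begin{enumerate}
\item[(i)] For almost every datum, the law of $\psi^\ell(\cdot,\cdot+t)$, with $t$ uniform in $[0,T]$, converges on $C^\infty(\R^2)$ as $T\to\infty$ to a law $\mathcal P_\ell$.
\item[(ii)] There are events of probability tending to $1$ such that, along any sequence of data in these events with $\ell\to\infty$, the laws $\mathcal P_\ell$ are tight and every limit point is a soliton condensate on $[0,i]$.
\end{enumerate}
In particular, Theorem \ref{thm:shape} applies to the long-time state, and for every bounded continuous $f:\C\to\R$,
\[
\lim_{\ell\to\infty}\lim_{T\to\infty}\frac1T\int_0^Tf(\psi^\ell(0,t))\,dt=\frac1\pi\int_\C f(w)e^{-|w|^2}dA(w)\qquad\text{in probability}.
\]
\end{theorem}

\begin{remark}
The limits are taken in the order stated. We do not estimate the relaxation time, and we do not claim that the limit point is unique as a random field.
\end{remark}

\section{Finite-gap tori and the Bergman kernel}\label{sec:exact}

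In this section we prove the first identity in \eqref{exact}. The second is deduced in Section \ref{sec:limit}.

\subsection{The torus}
Since $R$ has simple zeros, the components of $L\in\cT_\Lambda$ have no common zero. Hence a real combination of $L^1$ and $L^2$ is coprime to $L^3$, and $L\mapsto L\cdot L$ is a submersion at $L$. This map is proper. So the $\cT_\Lambda$ are the fibers of a real-analytic fibration over the connected space of $N$-point subsets of $\HH$. The vector fields
\[
Y_wL(z)=\frac{L(w)\times L(z)}{z-w}=-\frac{L(z)-L(w)}{z-w}\times L(z),\qquad w\in\R,
\]
have the same real span as the $\partial_k$. They span each tangent space, because no nonzero polynomial vector of degree less than $N$ is parallel to $L$. Haar measure is dual to $\partial_0\wedge\dots\wedge\partial_{N-1}$. Therefore averages of polynomials in $L$ are real-analytic in $\Lambda$.

\subsection{The Bergman kernel}
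Let $\Sigma$ be the compact curve $y^2=R(z)$. We denote its points by $z$ or $w$, a choice of $y$ being understood. Join each $\lambda_j$ to $\bar\lambda_j$ by a cut, so that the cuts are disjoint and symmetric. Let $A_j$ be a loop around the $j$-th cut on the sheet $y\sim z^N$, and put
\[
Z_n(z)=\det\Big[\oint_{A_j}(z-\mu)^n\mu^{k-1}\frac{d\mu}{y(\mu)}\Big]_{j,k=1}^N .
\]
Suppose $q\,dz/y$, with $\deg q<N$, has zero $A$-periods. Then it has no residue at infinity, so it is holomorphic, and hence zero. Thus $Z_0\ne0$. For each $j\ge0$ there is therefore a unique monic polynomial $Q_j$ of degree $N+j$ such that $Q_j/y=z^j+O(z^{-2})$ and $Q_j\,dz/y$ has zero $A$-periods.

Let $\cH_\Lambda$ be the space of twisted holomorphic functions that are square integrable on $\HH$, and let $B_\Lambda(z,w)$ be its reproducing kernel. The untwisted kernel is $B_\emptyset=-\pi^{-1}(z-\bar w)^{-2}$. Set
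\[
D_n[B](z,w)=\det\big[\partial_z^i\partial_{\bar w}^jB(z,w)\big]_{i,j=0}^{n-1},\qquad \Delta_n(z,w)=\frac{D_n[B_\Lambda](z,w)}{D_n[B_\emptyset](z,w)} .
\]
Regarding $B\,dz\,d\bar w$ as a bidifferential, we see that $\Delta_n$ does not depend on local coordinates.

\begin{lemma}\label{lem:berg}
The function $\Delta_n$ extends to $\Sigma\times\Sigma$, meromorphically in $z$ and $\bar w$. At the point $w=\infty$ of the sheet $y\sim w^N$, and on the diagonal over $\HH\setminus\Lambda$, we have
\[
\Delta_n(z,\infty)=y(z)^{-n}\det\big[Q_j^{(i)}(z)/i!\big]_{i,j=0}^{n-1},\qquad \Delta_n(z,z)=\prod_{k=1}^n\beta_k^\Lambda(z).
\]
\end{lemma}
\begin{proof}
The part of $\Sigma$ over $\HH$ is a bordered surface, whose double is $\Sigma$ with the reflection $J(z,y)=(\bar z,\bar y)$. Its Bergman kernel is $-\frac2\pi\partial_z\partial_{\bar w}$ of its Green function \cite{SS}. We obtain $B_\Lambda$ by subtracting the values on the two sheets. The Green function extends to $\Sigma$ as an odd function under $J$. So $B_\Lambda\,dz\,d\bar w$ extends, with poles only over $z=\bar w$, where it differs from $\pm B_\emptyset\,dz\,d\bar w$ by a regular term.

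Let $v$ be a single-valued function on $\Sigma$, harmonic near $A_j$, with $v\circ J=-v$. Since $JA_j=-A_j$, we get $\oint_{A_j}\partial v=\oint_{A_j}\bar\partial v$. The sum of these integrals is zero, so both vanish. Hence $B_\Lambda\,dz$ has zero $A$-periods.

In the coordinate $-1/\bar w$, the $j$-th derivative of $B_\emptyset$ at $w=\infty$ is $c_jz^j$ with $c_j\ne0$. By the above, that of $B_\Lambda$ is $c_jQ_j/y$. Taking Wronskians gives the first formula.

On the diagonal, $D_n$ is the Gram determinant of the functionals $\varphi\mapsto\varphi^{(i)}(z)$. Hence $D_k/D_{k-1}$ is the supremum of $|\varphi^{(k-1)}(z)|^2/\|\varphi\|^2$ over those $\varphi$ that vanish to order $k-1$ at $z$. Write $\varphi=u\zeta^{k-1}\zeta'$. In the untwisted case the supremum is attained at $u=1$, and the second formula follows.
\end{proof}

The proof shows that $Q_j$ does not depend on the cuts. By Cramer's rule it is real-analytic in $\Lambda$.

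\subsection{Separation of variables}
\begin{lemma}\label{lem:sov}
Let $F=L^3+iL^1$. Then $\E F(z)^n=\det[Q_j^{(i)}(z)/i!]_{i,j=0}^{n-1}$.
\end{lemma}
\begin{proof}
Send a polynomial $q$ of degree less than $N+n$ to its first $n$ Taylor coefficients at $z$ and the $A$-periods of $q\,d\mu/y$. Compute the determinant of this map in the two monic bases
\[
\{\mu^k\}_{k<N}\cup\{Q_j\}_{j<n},\qquad \{(\mu-z)^i\}_{i<n}\cup\{(\mu-z)^n\mu^k\}_{k<N}.
\]
This shows that the determinant in the lemma equals $Z_n(z)/Z_0$.

By analyticity, it is enough to prove $\E F^n=Z_n/Z_0$ for an open set of $\Lambda$. Take $\lambda_j=a_j+i\epsilon b_j$ with distinct real $a_j$, with $b_j>0$, and with $\epsilon$ small. Write
\[L=\prod_j(z-a_j)\Big(e_3+\sum_j\frac{v_j}{z-a_j}\Big).\]
Comparing principal parts turns $L\cdot L=R$ into
\[
|v_j|^2=\epsilon^2b_j^2+O(\epsilon^4),\qquad e_3\cdot v_j=-\sum_{k\ne j}\frac{v_j\cdot v_k}{a_j-a_k}+O(\epsilon^4).
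\]
By the implicit function theorem, $\cT_\Lambda$ is parametrized by angles $\theta_j$, with $v_j=\epsilon b_j(\cos\theta_j,\sin\theta_j,0)+O(\epsilon^2)$. The monic polynomial $F$ has simple zeros $\mu_j$. The numbers $y_j=e_2\cdot L(\mu_j)$ satisfy $y_j^2=R(\mu_j)$, and
\[
\mu_j=a_j-i\epsilon b_j\cos\theta_j+O(\epsilon^2),\qquad y_j=\epsilon b_j\sin\theta_j\prod_{k\neq j}(a_j-a_k)+O(\epsilon^2).
\]
So $(\mu_j,y_j)$ lies in the annulus $\Sigma_j\subset\Sigma$ over a small fixed disc about $a_j$. It winds once around this annulus with $\theta_j$, and does not wind with the other angles. The resulting map $\cT_\Lambda\to\prod\Sigma_j$ is thus homotopic to a parametrization of $\pm A_1\times\dots\times A_N$.

A direct computation gives $(Y_wF)(\mu_j)=iF(w)y_j/(w-\mu_j)$. Using Lagrange interpolation, we find
\[
Y_w\mu_j=\frac{-iF(w)y_j}{(w-\mu_j)F'(\mu_j)},\qquad \sum_j\frac{\mu_j^{k}\,Y_w\mu_j}{y_j}=-iw^{k}\quad(0\le k<N).
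\]
The last expression is constant on $\cT_\Lambda$. Hence Haar measure is a constant multiple of the pull-back of $\det[\mu_j^{k-1}]\bigwedge_j d\mu_j/y_j$. This form is holomorphic of top degree on $\prod\Sigma_j$, and so is its product with $F(z)^n=\prod(z-\mu_j)^n$. Both are closed, so we may integrate them over $\prod A_j$. This gives $Z_n/Z_0$.
\end{proof}

\subsection{Proof of the Legendre identity}
By Lemma \ref{lem:berg}, it suffices to prove on $\Sigma\times\Sigma$ that
\begin{equation}\label{twopoint}
\E P_n\big(S(z)\cdot\overline{S(w)}\big)=\Delta_n(z,w).
\end{equation}
By Laplace's integral for $P_n$, the average of $F(z)^n$ over rotations about $e_3$ is $y^nP_n(S(z)\cdot e_3)$. So Lemmas \ref{lem:berg} and \ref{lem:sov} give \eqref{twopoint} for $w=\infty$.

Now let $w_0$ lie over $\R$, and put $m(z)=w_0-1/z$. The polynomial $z^NL(m(z))/y(w_0)$ has a unit leading coefficient. Rotating this coefficient to $e_3$ identifies $\cT_\Lambda$ with $\cT_{m^{-1}\Lambda}$, modulo rotations about $e_3$. Since
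\[\frac1{m(z)-m(w)}=\frac{w^2}{z-w}+w,\]
the field $Y_{m(w)}$ becomes a constant multiple of $Y_w$, up to an infinitesimal rotation. The identification therefore preserves Haar measure. The left side of \eqref{twopoint} is rotation invariant, and the right side is conformally invariant. So \eqref{twopoint} holds at $w_0$, and then everywhere by analytic continuation.\qed

\section{The probability of a rogue wave}\label{sec:prob}

We first bound $\beta_k$ from above and construct the limit field. We then prove matching lower bounds for condensates and for gases.

\subsection{Potential-theoretic background}
Let $G(w,z)=\log|(w-\bar z)/(w-z)|$ and $G_\Omega$ be the Green functions of $\HH$ and $\Omega$. Put
\[\gamma(z)=\lim_{w\to z}(G-G_\Omega)(w,z)=\int G(a,z)\,\omega_\Omega(z,da).\]
Suppose that $K\subset\{|z|\le r_0\}$. From $G(a,z)=\frac12\log(1+4\Im a\Im z/|z-a|^2)$ we get
\begin{equation}\label{gamma}
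\gamma(i\eta)=\frac{2h+o(1)}{\eta^2}\quad(\eta\to\infty),\qquad \gamma(z)\le8r_0|\Im(1/z)|\quad(|z|\ge2r_0).
\end{equation}
Define $\beta_k^\Omega$ as in \eqref{beta}, with $u$ single-valued and holomorphic on $\Omega$ and the integral taken over $\Omega$. If $y$ has a single-valued zero-free branch on $\Omega$, restriction gives $\beta_k^\Lambda\le\beta_k^\Omega$.

\begin{lemma}\label{lem:upper}
If $\Omega$ is simply connected, then $\beta_k^\Omega(z)=e^{2k\gamma(z)}$. In general, $\log\beta_k^\Omega(i\eta)\le2k\gamma(i\eta)+C/\eta$ for large $\eta$, uniformly in $k$.
\end{lemma}
\begin{proof}
Let $g=G_\Omega(\cdot,z)$. It has $q$ critical points $c_i$, counted with multiplicity, where $q$ is the number of holes of $\Omega$. For $\varphi=u\zeta^{k-1}\zeta'$, the function
\[H=\log(|\varphi|/|\nabla g|)+kg-\sum_iG_\Omega(\cdot,c_i)\]
is subharmonic, and $H(z)=\log|u(z)|-k\gamma(z)-\sum G_\Omega(z,c_i)$. Let $d\omega_t=|\nabla g|\,|dw|/2\pi$ be harmonic measure on $\{g=t\}$. The coarea formula and the subharmonicity of $e^{2H}$ give
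\[
\int_\Omega|\varphi|^2dA=2\pi\int_0^\infty\!\!\int\frac{|\varphi|^2}{|\nabla g|^2}\,d\omega_t\,dt\ge2\pi\int_0^\infty e^{2H(z)-2kt}dt=\frac\pi ke^{2H(z)}.
\]
Hence $\log\beta_k^\Omega(z)\le2k\gamma(z)+2\sum G(z,c_i)$. If $q=0$, equality holds for $\varphi=f^{k-1}f'$, where $f$ maps $\Omega$ conformally onto the unit disc and $f(z)=0$.

It remains to show that the $c_i$ stay bounded as $z=i\eta\to\infty$. The function $v=G(\cdot,i\eta)-g$ is $O(1/\eta)$, and it extends harmonically to $|w|>r_0$ by reflection. So $|\nabla v|\le C/(\eta|w|^2)$ for $|w|\ge2r_0$. On the other hand, $|\nabla G|\ge2\eta/(|w|^2+\eta^2)$. Thus $\nabla g\neq0$ when $|w|$ and $\eta$ are both large.
\end{proof}

Laplace's integral gives $x^n\le P_n(x)\le(x+\sqrt{x^2-1})^n$ for $x\ge1$. If $\Lambda\subset\{|z|\le r_0\}$, we apply the lemma to the half-disc and obtain
\begin{equation}\label{moment}
\E|S(z)|^{2n}\le\exp\big(8r_0n(n+1)|\Im(1/z)|\big),\qquad|z|\ge2r_0 .
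\end{equation}
This bounds all moments of each $S_j$, and hence of each $\partial_x^m\psi$. So condition (ii) of Definition \ref{def:conf} is automatic for bounded spectra. In particular, the sequences of Assumption \ref{as:gas} are confined to $K$.

\subsection{The limit field}\label{sec:limit}
\begin{proposition}\label{prop:limit}
Let $\Lambda_N$ be confined to $K$. Then $\psi_{\Lambda_N}$ is tight in $C^\infty(\R^2)$. Let $\psi$ be the limit along a subsequence. There is an $r$ such that, almost surely, the series $S$ of $\psi$ converges for $|z|\ge r$, locally uniformly in $(x,t)$. Moreover:
\begin{enumerate}
\item[(a)] There is a random $\Theta\ge1$ with $\E e^{c\Theta^2}<\infty$ for some $c>0$, such that the operator norm satisfies $\log\|S(z)\cdot\sigma\|\le\Theta|\Im(1/z)|$ for $|z|\ge r$.
\item[(b)] $\E\,\partial_kF=0$ for every smooth function $F$ of finitely many $S_j$ with polynomially bounded gradient.
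\item[(c)] $\E P_n(|S(z)|^2)=\lim_N\prod_{k\le n}\beta_k^{\Lambda_N}(z)\le\prod_{k\le n}\beta_k^\Omega(z)$ for $z\in\HH$ with $|z|\ge r$.
\item[(d)] $\E I_0(s|\psi|)=\lim_n\E P_n(|S(2in/s)|^2)$ for $s>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Tightness follows from stationarity, the moment bounds, \eqref{NLS} and Sobolev embedding. Property (b) holds on each torus and passes to the limit.

Choose branches of $y$ on domains exhausting $\Omega$. By normal families, $\limsup_N\beta_k^{\Lambda_N}\le\beta_k^\Omega$. The moments of the functions $L/y$ are bounded locally uniformly in $\Omega$, and by \eqref{Sx} so are those of their $x$-derivatives. Along a further subsequence these functions converge in law, jointly with $\psi_{\Lambda_N}$, to some $\tilde S(z;x)$. This function is holomorphic in $\Omega$, and it satisfies $\tilde S\cdot\tilde S=1$ and the differential equation in \eqref{Sx} with potential $\psi$. It also satisfies (c), and \eqref{moment} for $z\in\HH$.

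Put $\xi=1/z$. Since $|\tilde S|^2=1+2|\Im\tilde S|^2$, we have $\E|\Im\tilde S|^2\le C|\Im\xi|$. So, for fixed $x$, the mean of $|\Im\tilde S|$ over the layer $|\Im\xi|<\epsilon$, $|\xi|<1/(2r_0)$ tends to zero almost surely along a sequence $\epsilon\to0$. The odd extension of $\Im\tilde S$ is then weakly harmonic. Thus $\tilde S$ extends holomorphically to $|\xi|<1/(2r_0)$, with real values for real $\xi$.

When $\tilde S\cdot\tilde S=1$, we have $|\tilde S|^2=\cosh2\vartheta$, where $\vartheta=\log\|\tilde S\cdot\sigma\|$. By \eqref{moment} and subharmonicity, $\vartheta_*=\sup_{|z|\ge3r_0}\vartheta$ satisfies $\E e^{2n\vartheta_*}\le e^{Cn^2}$, so it has a Gaussian tail. The function $\vartheta$ is subharmonic and vanishes on $\R$. Comparison with harmonic measure in a half-disc of the $\xi$-plane gives (a) for $\tilde S$, with $\Theta=1+C\vartheta_*$.

By stationarity, $e^{\vartheta_*}$ is locally integrable in $x$. We may therefore expand the integrated differential equation at $z=\infty$. The top order gives $\tilde S(\infty)=\pm e_3$, with a sign independent of $x$. Uniqueness of the formal solution then gives $S=\pm\tilde S$. By \eqref{flows}, the $L^3(\PP)$ norms of $S_j$ and $\nabla_{x,t}S_j$ are $O((3r_0)^j)$. Sobolev embedding on unit squares gives convergence for $|z|\ge r=6r_0$, locally uniformly in $(x,t)$.

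Finally, $|S(2in/s)|^2=1+s^2|\psi|^2/(2n^2)+O(n^{-4})$. The Mehler--Heine formula gives $P_n(|S(2in/s)|^2)\to I_0(s|\psi|)$. These variables are dominated by $e^{2n\vartheta}\le e^{s\Theta}$, which proves (d).
\end{proof}

Applying the proposition to a constant sequence completes the proof of Theorem \ref{thm:exact}. Together with Lemma \ref{lem:upper} and \eqref{gamma}, it also gives, for every limit field,
\begin{equation}\label{mgfup}
\log\E I_0(s|\psi|)\le\tfrac12hs^2+Cs,\qquad\text{with $C=0$ if $\Omega$ is simply connected.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:ray}}
We show that the branch points impose a Dirichlet condition on $K$, as in the crushed ice problem \cite{RT}.

Choose $d\le1/N$ with $\log(1/d)=o(N)$ so that the discs $D(z_j,d)$ are disjoint, lie in $\HH$, and contain no other point of $\Lambda_N$. Let $\rho_N$ be normalized area on their union. In the Green energy $\iint G\,d\rho_Nd\rho_N$, the diagonal terms contribute $O(N^{-1}\log(1/d))\to0$. The others equal $N^{-2}\sum_{i\ne j}G(z_i,z_j)$, which tends to $\iint G\,d\rho\,d\rho<\infty$ by \eqref{points}. Hence $\rho_N\to\rho$ strongly in the dual of the Dirichlet space $\dot H_0^1(\HH)$.

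A twisted test function $v$ is antiperiodic on small circles about $z_j$, so $\int|v|^2d\theta\le4\int|v_\theta|^2d\theta$ on each of them. Summing over the discs gives
\begin{equation}\label{hardy}
\int|v|^2d\rho_N\le\frac CN\int_\HH|\nabla v|^2dA .
\end{equation}

Let $\varphi$ be holomorphic and square integrable on $\Omega$. Take domains $\Omega_N\uparrow\Omega$ on which $y$ is single-valued, and regard $\varphi_N=\varphi1_{\Omega_N}$ as a twisted function. We claim that $\dist_{L^2}(\varphi_N,\cH_{\Lambda_N})\to0$.

By Weyl's lemma, the orthogonal complement of $\cH_{\Lambda_N}$ is the closure of the functions $\partial v$, with $v$ twisted, smooth and compactly supported in $\HH\setminus\Lambda_N$. For these, $\|\nabla v\|=2\|\partial v\|$. If the claim fails, then along a subsequence there are such $v_N$ with $\|\nabla v_N\|=1$ and $|\langle\varphi_N,\partial v_N\rangle|\ge c>0$. We may assume that $|v_N|\rightharpoonup W$ in $\dot H_0^1(\HH)$ and that $v_N\rightharpoonup v$ in $H^1_{\rm loc}(\Omega)$. Then $|v|=W$ on $\Omega$.

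By \eqref{hardy} and the strong convergence of $\rho_N$, we have $\int W\,d\rho=0$. So $W$ has zero trace on the arcs of $K$ and vanishes on its domains. Hence $v\in\dot H_0^1(\Omega)$, and $\langle\varphi_N,\partial v_N\rangle\to\langle\varphi,\partial v\rangle=0$. This contradiction proves the claim.

The projections of $\varphi_N$ onto $\cH_{\Lambda_N}$ thus converge to $\varphi$ locally uniformly in $\Omega$, and inner products converge as well. Now $D_n[B](z,z)$ is the supremum, over $n$ independent elements of the space, of the squared modulus of their Wronskian at $z$ divided by their Gram determinant. It follows that $\liminf_N\prod_{k\le n}\beta_k^{\Lambda_N}\ge\prod_{k\le n}\beta_k^\Omega$. Proposition \ref{prop:limit}(c) and Lemma \ref{lem:upper} give
\[\E P_n(|S(z)|^2)=e^{n(n+1)\gamma(z)} .\]
By part (d) and \eqref{gamma}, $\E e^{s\Re\psi}=\E I_0(s|\psi|)=e^{hs^2/2}$. The law of $\psi$ is phase invariant, so it is complex Gaussian with $\E|\psi|^2=2h$.\qed

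\subsection{Proof of Theorem \ref{thm:tail}}
The next lemma, proved in Appendix \ref{app:A}, supplies test functions for \eqref{beta}.

\begin{lemma}\label{lem:disc}
Under Assumption \ref{as:gas}, let $u(w)=u_0(w)+\int f(a)(w-a)^{-1}d\rho(a)$. Here $u_0$ is bounded and holomorphic in $\HH$, and $f$ is bounded with compact support in $\HH$. Then, for $z\in\Omega$,
\[
\underline\beta_k(z):=\liminf_N\beta_k^{\Lambda_N}(z)\ge\frac{|u(z)|^2}{\int|u|^2m_k\,dA+2\pi\tau\int|f|^2m_k\,d\rho}.
\]
In particular, $\underline\beta_k\ge1$.
\end{lemma}

Fix $0<\delta<1$. Choose a finite union $K_1$ of disjoint compact smooth arcs, each inside an open arc or an open domain of $K$, such that $h_1=\hcap K_1\ge h-\delta$. Such a set is obtained by shortening the arcs of $K$, and by cutting open curves that run just inside the boundaries of its domains.

Let $U$ be the bounded harmonic function in $\HH\setminus K_1$ with boundary values $\Im w$. It is a Green potential, $U=\sum_i\int G(\cdot,a)\,d\nu_i(a)$, with a positive measure $\nu_i$ on the $i$-th arc. Moreover,
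\[0\le U\le\Im w,\qquad U\le\frac{C\Im w}{1+|w|^2},\qquad\eta U(i\eta)\to h_1.\]
Given $s>0$, let $s_i$ be the largest number in $[0,(1-\delta)s]$ for which $s_i\nu_i$ has integer mass. Let $0\le\chi\le1$ be a fixed smooth cutoff. We require that it vanish near those arcs of $K_1$ that lie in domains of $K$, and that it equal $1$ outside a compact subset of these domains. Put
\[u(w)=\chi(w)\exp\Big(\sum_is_i\int\log\frac{w-\bar a}{w-a}\,d\nu_i(a)\Big).\]
This function is single-valued, and $|u|\le e^{(1-\delta)sU}$. The distribution $\bar\partial u$ comes from $\bar\partial\chi$ and from the jumps across the remaining arcs. The density of $\rho$ is bounded below on these sets. So $u$ has the form required in Lemma \ref{lem:disc}, with $|f|\le Ce^{(1-\delta)s\Im w}$ and with $f$ supported in a fixed compact subset of $\HH$.

Take $z=i\eta$ and $k=\lceil s\eta/2\rceil$, and let $\eta\to\infty$. Then $\eta m_k(w)\to\frac{2s}\pi e^{-2s\Im w}$, with a bound $C_se^{-c_s\Im w}$ for $|w|\le\eta$. For $|w|>\eta$ we have $\eta U\le C(1-|\zeta|^2)$, and $\int(1-|\zeta|^2)m_k\,dA=1/(k+1)\to0$. Since $|u|^2-1\le2sUe^{2(1-\delta)sU}$, dominated convergence gives
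\begin{align*}
\limsup\eta\int(|u|^2-1)m_k\,dA&\le Cs^2\int Ue^{-2\delta s\Im w}dA\le C_\delta,\\
\limsup\eta\int|f|^2m_k\,d\rho&\le Cs\,e^{-c\delta s}\le C_\delta,
\end{align*}
with $C_\delta$ independent of $s$. Also $\liminf\eta\log|u(i\eta)|\ge(1-\delta)h_1s-C_\delta$. Using $\log x\le x-1$ in Lemma \ref{lem:disc}, we obtain
\[\liminf_{\eta\to\infty}\ \frac\eta2\log\underline\beta_{\lceil s\eta/2\rceil}(i\eta)\ge(1-\delta)h_1s-C_\delta .\]

For $\eta=2n/s_*$, the sum $\sum_{k\le n}\log\underline\beta_k(i\eta)$ is the integral of $\frac\eta2\log\underline\beta_{\lceil s\eta/2\rceil}(i\eta)\ge0$ over $0<s<s_*$. Fatou's lemma and Proposition \ref{prop:limit}(c),(d) give
\[\log\E I_0(s_*|\psi|)\ge\tfrac12(1-\delta)(h-\delta)s_*^2-C_\delta s_* .\]
With \eqref{mgfup}, this shows that $s^{-2}\log\E I_0(s|\psi|)\to h/2$. The same limit holds for $\E e^{s|\psi|}$, because $c_\delta e^{(1-\delta)x}\le I_0(x)\le e^x$. The G\"artner--Ellis theorem, applied to $|\psi|/A$ with speed $A^2$, yields \eqref{tail}.\qed

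\section{The Painlev\'e--III Rogue Wave}\label{sec:shape}

\subsection{The model problem}
\begin{RHP}\label{rhp}
Find a $2\times2$ matrix $M(Z;X,T)$, analytic for $|Z|\ne1$, such that $M\to I$ as $Z\to\infty$, and whose continuous boundary values on $|Z|=1$ satisfy
\[M_{\rm ext}=M_{\rm int}\,e^{-i(XZ+TZ^2)\sigma_3}e^{-2i\sigma_1/Z}e^{i(XZ+TZ^2)\sigma_3}.\]
\end{RHP}
By \cite[Section 2]{BLM}, this problem has a unique solution for all $(X,T)\in\R^2$, and $\Psi_{III}=2i\lim ZM_{12}$ is a global solution of \eqref{NLS}. The matrix $Me^{-i(XZ+TZ^2)\sigma_3}$ solves the corresponding system \eqref{Lax}. So the series of $\Psi_{III}$ is given for $|Z|>1$ by $S^{III}\cdot\sigma=M\sigma_3M^{-1}$. At the origin $M_{\rm ext}=e^{-2i\sigma_1/Z}$, and therefore
\begin{equation}\label{SIII}
S^{III}(Z;0,0)=\cos(4/Z)\,e_3-\sin(4/Z)\,e_2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:shape}}
We use only \eqref{tail} and Proposition \ref{prop:limit}. Let $\PP_A$ and $\E_A$ denote conditioning on $a>A$. By \eqref{tail}, $a/A\to1$ in every $L^p(\PP_A)$. Since $\PP(a>A)\ge e^{-CA^2}$ and $\Theta$ has a Gaussian tail, $\Theta/A$ is bounded in every $L^p(\PP_A)$. Cauchy's estimate on $|z|=r\Theta$ gives $|S_j|\le C_j\Theta^j$.

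We first show that a large wave is nearly critical for every flow. Let $\mathcal I=a^2=S_1\cdot S_1$. Apply Proposition \ref{prop:limit}(b) to smooth approximations of $\max(\mathcal I-A^2,0)\,\partial_k\mathcal I$. This gives
\[\E_A(\partial_k\mathcal I)^2=-\E_A\big[(\mathcal I-A^2)\,\partial_k^2\mathcal I\big].\]
If $S_j$ is given weight $j$, then $\partial_k^2\mathcal I$ is a polynomial of weight $2k+2$. So the right side is $o(A^{2k+4})$. By \eqref{flows}, $\partial_k\mathcal I=-4\det(S_1,S_{k+1},e_3)$. Hence
\begin{equation}\label{crit}
A^{-k-2}\det(S_1,S_{k+1},e_3)\to0\quad\text{in $\PP_A$-probability, for every }k\ge1 .
\end{equation}

Let $\hat S$ be the series of the rescaled solution in \eqref{rescaled}. At the origin, $\hat S(Z)$ is $S(aZ/4)$, rotated about $e_3$ so that $\hat S_1=-4e_2$. By \eqref{crit}, $e_1\cdot\hat S_j\to0$ in probability for every $j$. As a function of $\xi=1/Z$, $\hat S$ is holomorphic for $|\xi|<a/(4r)$, where
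\[\log\|\hat S\cdot\sigma\|\le4(\Theta/a)|\Im\xi| .\]
By Montel's theorem, the laws of $\hat S$ on each fixed disc are tight as $A\to\infty$. Every limit is almost surely an entire function of $\xi$ of exponential type, with vanishing first component.

For such a limit, put $E_\pm=(e_3\mp ie_2)\cdot\hat S$. Then $E_+E_-=1$ and $E_+=1+4i\xi+O(\xi^2)$. A zero-free entire function of exponential type is an exponential, so $E_\pm=e^{\pm4i\xi}$. Thus the limit is \eqref{SIII}.

Consequently, $\hat S(\cdot;0,0)\to S^{III}(\cdot;0,0)$ in probability in the Banach space of bounded holomorphic functions on $|Z|>2$. In this space, the flows \eqref{flows} are ordinary differential equations with bounded quadratic right-hand sides. Since $S^{III}$ is a global solution, continuous dependence on the data gives $\hat S\to S^{III}$ locally uniformly in $(X,T)$, together with all derivatives. Taking the coefficient of $1/Z$ proves \eqref{rescaled}.\qed

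\section{The noisy plane wave}\label{sec:MI}

We first replace time averages by finite-gap averages, and then verify Assumption \ref{as:cond}.

\subsection{Reduction to finite-gap tori}
The \textit{periodic spectrum} of an $\ell$-periodic potential is the spectrum of
\[\mathcal D=\begin{pmatrix}i\partial_x&-i\psi\\-i\bar\psi&-i\partial_x\end{pmatrix}\]
on $2\ell$-periodic functions. We use the following results of Kappeler and Topalov.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2, Corollary 1.1]{KT}}]\label{thm:KT}
Potentials with simple periodic spectrum are dense in every $H^m$. Each of them has an invariant neighborhood $\mathcal W$ in $L^2$ with real-analytic Birkhoff coordinates $(\mathfrak z_n)_{n\in\Z}$. These restrict to analytic coordinates on each $\mathcal W\cap H^m$, with values in the corresponding weighted sequence space.

On $\mathcal W\cap H^1$, the Hamiltonian $H$ depends only on the actions $I_n$, which are constant multiples of $|\mathfrak z_n|^2$. Equation \eqref{NLS} becomes $\dot{\mathfrak z}_n=-i\omega_n\mathfrak z_n$, where $\omega_n=\partial H/\partial I_n$. The same applies to the other Hamiltonians of the hierarchy.

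The tori $I=\mathrm{const}$ are connected components of isospectral sets. They have one circle for each conjugate pair of simple eigenvalues. All other eigenvalues are real, with algebraic and geometric multiplicity two.
\end{theorem}

A finite-dimensional torus in $\mathcal W$ is one of the $\cT_\Lambda$, where $\Lambda$ is the set of its eigenvalues in $\HH$. Indeed, by the standard finite-gap construction \cite{BBEIM}, removing from the traceless part of the monodromy matrix the scalar factor that vanishes at the double eigenvalues leaves a polynomial $L\cdot\sigma$ with $L\in\cT_\Lambda$. This embeds the torus in $\cT_\Lambda$, which has the same dimension, so the embedding is onto. The hierarchy acts by translations on both tori, so the Haar measures agree.

The following lemma is proved in Appendix \ref{app:B}.

\begin{lemma}\label{lem:nonres}
For every nonzero, finitely supported integer vector $\mathbf n$, the zero set of $\mathbf n\cdot\omega$ in $\mathcal W\cap H^1$ has empty interior.
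\end{lemma}

The zero set of a real-analytic function on an open subset of $H^1$ is null for the law of \eqref{noise}, provided it has empty interior. To see this, choose locally a trigonometric polynomial direction along which the function is not identically zero, and use Fubini's theorem. We apply this to countably many local discriminants of the spectrum, and to the functions $\mathbf n\cdot\omega$. Almost surely, then, the datum is smooth, has simple spectrum, and has rationally independent frequencies. By the Kronecker--Weyl theorem, its orbit equidistributes on its torus. This proves Theorem \ref{thm:MI}(i), with $\mathcal P_\ell$ given by Haar measure.

Now set $\mathfrak z_n=0$ for $|n|>n_0$. As $n_0\to\infty$, this truncation converges uniformly on the torus in every $H^m$. We may therefore choose a finite-gap datum within $\varepsilon_\ell^2$ of \eqref{noise} in $C^{\lceil\ell\rceil}$, whose torus $\cT_{\Lambda}$ gives a law within $1/\ell$ of $\mathcal P_\ell$ in the Prokhorov metric. It remains to verify Assumption \ref{as:cond} for these sets $\Lambda$.

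\subsection{The spectrum}
Write $\varepsilon=\varepsilon_\ell$. With probability tending to $1$, we have $|g_n|\le\ell+|n|$ for all $n$. Then $\|\phi\|_{C^m}\le C_m\varepsilon\ell^2$ for all $m$. The estimates below apply equally to the truncated datum. We take $p_0$ larger than the absolute exponents that occur in them.

For $\psi=1$, the operator $\mathcal D$ acts on the mode $e^{ikx}$, $k\in(\pi/\ell)\Z$, by the matrix
\[
\mathcal D_k=\begin{pmatrix}-k&-i\\-i&k\end{pmatrix},\qquad\|(\mathcal D_k-z)^{-1}\|\le\frac{|z|+|k|+1}{|z^2-k^2+1|}.
\]
By the Neumann series, the perturbed spectrum lies within $O(\ell\sqrt\varepsilon)$ of the points $\pm\sqrt{k^2-1}\in\R\cup[-i,i]$. Since $\HH\setminus[0,i]$ is simply connected, condition (i) of Definition \ref{def:conf} holds for $K=[0,i]$.

Next we estimate the splitting of the unstable double points; compare \cite{GS}. Let $0<k<1$ with $\eta=\sqrt{1-k^2}\ge1/\ell$, and put $\varkappa=ik-\eta$. The eigenvalue $i\eta$ has the eigenvectors $e^{ikx}(1,\varkappa)^\top$ and $e^{-ikx}(1,\bar\varkappa)^\top$. Its distance from the rest of the spectrum is at least $c\ell^{-2}$. On a circle of half this radius about $i\eta$, the resolvent is $O(\ell^4)$. The Riesz projection reduces the perturbed operator to the matrix
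\[
\Big(i\eta+\frac{i\Re\hat\phi(0)}\eta\Big)I+\begin{pmatrix}0&b_k\\b_{-k}&0\end{pmatrix}+O(\ell^C\varepsilon^2),\qquad
b_k=\frac{i\big(\bar\varkappa\,\hat\phi(2k)+\varkappa\,\overline{\hat\phi(-2k)}\big)}{2\eta\varkappa},
\]
where $\hat\phi(\xi)$ is the coefficient of $e^{i\xi x}$. Each $b_{\pm k}$ is a complex Gaussian with variance at least $c\varepsilon^2$. So all of them exceed $\varepsilon/\ell$ in modulus with probability $1-O(1/\ell)$. On this event the discriminant is $4b_kb_{-k}+O(\ell^C\varepsilon^3)$. The two eigenvalues are then at least $\varepsilon/\ell$ apart, and they lie within $O(\ell^C\varepsilon)$ of $i\eta$.

Choose one eigenvalue from each pair as $z_j$. Their number is $N\sim\ell/\pi$. They satisfy \eqref{points} with $\alpha=1/2$, where $\rho$ is the image of the uniform law on $[0,1]$ under $k\mapsto i\sqrt{1-k^2}$. The separation condition of Assumption \ref{as:cond} holds because $\log(\ell/\varepsilon)=o(N)$.

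\subsection{Proof of Theorem \ref{thm:MI}}
Only condition (ii) of Definition \ref{def:conf} remains. For an eigenfunction $\Phi$ with eigenvalue $z$, put $D=|\Phi_1|^2-|\Phi_2|^2$ and $W=\bar\Phi_1\Phi_2$. Then
\[D_x=2\Im z\,|\Phi|^2+4\Re(\psi W),\qquad W_x=2i\Re z\,W-\bar\psi D .\]
Integrate the first identity, and the imaginary part of $\psi$ times the second, over a period. This gives the known bound $|\Re z\Im z|\le\frac12\|\psi_x\|_\infty$; see \cite{BOT}.

In $|z|\ge2$, each unperturbed double point produces exactly two nearby eigenvalues. Hence
\[\sum_{\lambda\in\Lambda,\ |\lambda|>3}(\Im\lambda)^2\le C\ell(\varepsilon\ell^2)^2\le1 .\]
Cover $\Lambda$ by the half-disc of radius $3$ and by vertical segments joining the remaining points to $\R$. Half-plane capacity is subadditive, so this set has capacity at most $10$. By \eqref{mgfup}, all moments of $\psi_\Lambda$ are bounded uniformly in $\ell$.

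For the derivatives we use the conservation laws. For each $m\ge1$ there is a conserved density $|\partial_x^m\psi|^2+\mathcal R_m$. Each monomial of $\mathcal R_m$ contains at most $2m-2$ derivatives in total, and at most $m$ on any factor. The expectation of this density equals its spatial mean at the datum, which is bounded uniformly in $\ell$.

Write $\|\cdot\|_p$ for the norm in $L^p(\PP)$. The Gagliardo--Nirenberg inequality on a unit interval, stationarity, and the moment bounds for $\psi$ give
\[\|\partial_x^j\psi\|_p\le C(1+\|\partial_x^m\psi\|_2)^{j/m},\qquad0<j<m,\quad p<2m/j .\]
By H\"older's inequality, $\|\partial_x^m\psi\|_2^2\le C(1+\|\partial_x^m\psi\|_2)^{2-2/m}$. So $\|\partial_x^m\psi\|_2$ is bounded. Since $m$ is arbitrary, the displayed inequality bounds all moments of all derivatives.

Thus Assumption \ref{as:cond} holds with $K=[0,i]$, which proves part (ii). The last assertion follows from Theorem \ref{thm:ray} with $h=1/2$.\qed

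\appendix
\section{Proof of Lemma \ref{lem:disc}}\label{app:A}

By \eqref{points}, $\rho$ has finite logarithmic energy. For $a,b$ in a bounded set,
\begin{equation}\label{logker}
\int\frac{m_k\,dA}{|w-a||w-b|}\le C\big(1+\big|\log|a-b|\big|\big).
\end{equation}
By bounded approximation, we may therefore assume that $f$ is continuous. Define the twisted holomorphic function
\[
u_N=T_N\Big(u_0+\frac1N\sum_j\frac{f(z_j)}{w-z_j}\Big),\qquad T_N=\prod_j\frac{w-z_j}{\sqrt{(w-z_j)^2-d_j^2}} .
\]
By \eqref{points}, the $z_j$ are at least $cN^{-1/\alpha}$ apart. The discs $B_j=D(z_j,N^{1/4}|d_j|)$ are therefore disjoint, and $|T_N|=1+O(N^{-1/2})$ outside them. In particular, $|u_N(z)|\to|u(z)|$.

Inside $B_j$ we have $|T_N|^2\le C|w-z_j|^2/|(w-z_j)^2-d_j^2|$. The terms of the bracket other than the $j$-th sum to $O(N^{1/\alpha})$. Hence
\[\sum_j\int_{B_j\cap\HH}|u_N|^2m_k\,dA\le C\sum_j\big(N^{2/\alpha+1/2}|d_j|^2+N^{-2}\log N\big)\to0 .\]

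The integral outside the discs is at most $1+o(1)$ times
\[\int\Big|u_0+\frac1N\sum_jf(z_j)\frac{1_{w\notin B_j}}{w-z_j}\Big|^2m_k\,dA .\]
Expand the square. By \eqref{points}, the bound \eqref{logker} is uniformly integrable over the pairs $i\ne j$. So the terms other than the diagonal ones converge to $\int|u|^2m_k\,dA$. The diagonal terms equal
\[\frac1{N^2}\sum_j|f(z_j)|^2\Big(2\pi m_k(z_j)\log\frac1{N^{1/4}|d_j|}+O(1)\Big)\le2\pi\tau\int|f|^2m_k\,d\rho+o(1).\]
Inserting $u_N$ in \eqref{beta} proves the lemma.\qed

\section{Proof of Lemma \ref{lem:nonres}}\label{app:B}

Suppose that $\mathbf n\cdot\omega=0$ on an open set. This set contains a finite-gap point with $I_j\ne0$ whenever $\mathbf n_j\ne0$. Near that point, $H(I+s\mathbf n)=H(I)$. Differentiating, we see that \textit{all} the frequencies $\omega_j$ are constant along the family of finite-gap tori $I+s\mathbf n$, for small $s$. Let $\Gamma\subset\R$ be the countable group that they generate, and let $\Lambda_s$ be the branch points of these tori.

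For a finite-gap solution and large real $z$, the system \eqref{Lax} has a Baker--Akhiezer solution $\Phi$ \cite[Chapter 4]{BBEIM}. It equals $e^{-i(p(z)x+q(z)t)}$ times a smooth function on the torus, evaluated along the orbit, and $|\Phi_2|<|\Phi_1|$. Here $p=z+O(1/z)$ and $q=z^2+O(1/z)$ depend continuously on $\Lambda$, and $yp'$ and $yq'$ are polynomials.

If $p(z)\in(\pi/\ell)\Z$, then $\Phi_1^2-\bar\Phi_2^2$ is a nonzero $\ell$-periodic solution of the linearized NLS equation. Apply to it a differential $d\mathfrak z_j$ that does not annihilate it. By Theorem \ref{thm:KT}, the result has the form $(c_0+c_1t)e^{-i\omega_jt}$. It also has the form $e^{2iqt}f_+(t)+e^{-2iqt}f_-(t)$, where $f_\pm$ are quasi-periodic with frequencies in $\Gamma$. Hence $2q(z)\in\Gamma$.

By continuity, $q_s\circ p_s^{-1}(\pi n/\ell)$ is independent of $s$ for all large integers $n$. Since $q_s\circ p_s^{-1}$ is meromorphic at infinity, it is itself independent of $s$. The germ $f=p_s^{-1}\circ p_0=z+O(1/z)$ therefore satisfies
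\[f^*(dp_s^2)=dp_0^2,\qquad\frac{dq_s}{dp_s}\circ f=\frac{dq_0}{dp_0}.\]

Each $dq/dp$ is a rational function with a simple pole at infinity, so $f$ is algebraic. The rational quadratic differentials $dp^2$ have a fourth-order pole at infinity, and at most simple poles elsewhere. By the first identity, $z$ and $f$ have the same poles on the Riemann surface of $f$. By the second, the branch of $f$ at any such pole is the original germ. So $z$ and $f$ both have degree one, and $f(z)=z$.

Thus $dp_s^2=dp_0^2$. The branch points are exactly the points of odd order of this differential, so $\Lambda_s=\Lambda_0$. The distinct tori $I+s\mathbf n$ would then all equal $\cT_{\Lambda_0}$, which is impossible.\qed

\begin{thebibliography}{99}\small
\bibitem{Ag} D.~S. Agafontsev, \textit{Rogue waves from noise-induced modulational instability of a plane wave}, arXiv:2606.01406.
\bibitem{AZ} D.~S. Agafontsev and V.~E. Zakharov, \textit{Integrable turbulence and formation of rogue waves}, Nonlinearity 28 (2015), 2791.
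\bibitem{BBEIM} E.~D. Belokolos, A.~I. Bobenko, V.~Z. Enol'skii, A.~R. Its and V.~B. Matveev, \textit{Algebro-Geometric Approach to Nonlinear Integrable Equations}, Springer, 1994.
\bibitem{BT} M. Bertola and A. Tovbis, \textit{Dirichlet energy and focusing NLS condensates of minimal intensity}, arXiv:2412.19373.
\bibitem{BLM} D. Bilman, L. Ling and P.~D. Miller, \textit{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. 169 (2020), 671--760.
\bibitem{BOT} G. Biondini, J. Oregero and A. Tovbis, \textit{On the spectrum of the periodic focusing Zakharov--Shabat operator}, J. Spectr. Theory 12 (2023), 939.
\bibitem{CE} T. Congy and G.~A. El, \textit{Soliton gas resolution and statistics of random wave fields in semiclassical integrable turbulence}, arXiv:2605.06306.
\bibitem{Congy} T. Congy, G.~A. El, G. Roberti, A. Tovbis, S. Randoux and P. Suret, \textit{Statistics of extreme events in integrable turbulence}, arXiv:2307.08884.
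\bibitem{DV} G. Del Vecchio Del Vecchio, A. Bastianello, A. De Luca and G. Mussardo, \textit{Exact out-of-equilibrium steady states in the semiclassical limit of the interacting Bose gas}, arXiv:2002.01423.
\bibitem{DGV} G. Dematteis, T. Grafke and E. Vanden-Eijnden, \textit{Rogue waves and large deviations in deep sea}, Proc. Natl. Acad. Sci. USA 115 (2018), 855.
\bibitem{ET} G. El and A. Tovbis, \textit{Spectral theory of soliton and breather gases for the focusing nonlinear Schr\"odinger equation}, Phys. Rev. E 101 (2020), 052207.
\bibitem{FFM} H. Flaschka, M.~G. Forest and D.~W. McLaughlin, \textit{Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation}, Comm. Pure Appl. Math. 33 (1980), 739--784.
\bibitem{GGKS} M.~A. Garrido, R. Grande, K.~M. Kurianski and G. Staffilani, \textit{Large deviations principle for the cubic NLS equation}, Comm. Pure Appl. Math. 76 (2023).
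\bibitem{Gelash} A. Gelash, D. Agafontsev, V. Zakharov, G. El, S. Randoux and P. Suret, \textit{Bound state soliton gas dynamics underlying the spontaneous modulational instability}, Phys. Rev. Lett. 123 (2019), 234102.
\bibitem{GMM} A. Gkogkou, G. Mazzuca and K.~D.~T-R McLaughlin, \textit{Painlev\'e universality classes for the maximal amplitude solution of the focusing nonlinear Schr\"odinger equation with randomness}, arXiv:2602.05101.
\bibitem{GS} P.~G. Grinevich and P.~M. Santini, \textit{The finite gap method and the periodic NLS Cauchy problem of the anomalous waves, for a finite number of unstable modes}, arXiv:1810.09247.
\bibitem{KT} T. Kappeler and P. Topalov, \textit{Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation}, arXiv:2002.11638.
\bibitem{Kraych} A.~E. Kraych, D. Agafontsev, S. Randoux and P. Suret, \textit{Statistical properties of the nonlinear stage of modulation instability in fiber optics}, Phys. Rev. Lett. 123 (2019), 093902.
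\bibitem{NS} A. Nakayashiki and F.~A. Smirnov, \textit{Cohomologies of affine hyperelliptic Jacobi varieties and integrable systems}, Comm. Math. Phys. 217 (2001), 623--652.
\bibitem{Previato} E. Previato, \textit{Hyperelliptic quasi-periodic and soliton solutions of the nonlinear Schr\"odinger equation}, Duke Math. J. 52 (1985), 329--377.
\bibitem{RT} J. Rauch and M. Taylor, \textit{Potential and scattering theory on wildly perturbed domains}, J. Funct. Anal. 18 (1975), 27--59.
\bibitem{SS} M. Schiffer and D.~C. Spencer, \textit{Functionals of Finite Riemann Surfaces}, Princeton University Press, 1954.
\bibitem{TW} A. Tovbis and F. Wang, \textit{Soliton condensates for the focusing nonlinear Schr\"odinger equation: a non-bound state case}, arXiv:2312.16406.
\end{thebibliography}
\end{document}
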